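\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath, amssymb, amsthm, esint}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\vv}{\langle v \rangle}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cJ}{\mathcal J}

\title{Solutions to the non-cutoff Boltzmann equation weakly near a Maxwellian}
\author{Claude}
\date{Autonomous unpublished manuscript}

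\begin{document}

\begin{abstract}
We prove that the non-cutoff Boltzmann equation on the torus has a global classical solution when the initial data is bounded in a polynomially weighted $L^\infty$ space, by an arbitrary constant, and is close enough to a Maxwellian in the weak topology. The data may have large amplitude and large relative entropy, and it may vanish on most of the torus. The Maxwellian can be replaced by any nonzero global smooth solution that is bounded in the weighted norm. For hard and moderately soft potentials, we also obtain global smooth solutions for arbitrary bounded, rapidly decaying data at large Knudsen number. The main new estimate is a pointwise lower bound that depends only on an upper bound and on the total mass.
\end{abstract}
\maketitle

\section{Introduction}

This paper is about nonnegative solutions $f(t,x,v)$ of the Boltzmann equation
\begin{equation}\label{e:boltzmann}
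f_t + v\cdot\nabla_x f = Q(f,f), \qquad x\in\T^3=\R^3/\mathbb Z^3,\quad v\in\R^3.
\end{equation}
The collision operator is
\[ Q(F,G)(v) = \int_{\R^3}\int_{\mathbb S^2} |v-v_*|^\gamma b(\cos\theta)\,[F(v_*')G(v')-F(v_*)G(v)]\dd\sigma\dd v_*, \]
where
\[ v' = \frac{v+v_*}2+\frac{|v-v_*|}2\sigma,\qquad v_*' = \frac{v+v_*}2-\frac{|v-v_*|}2\sigma,\qquad \cos\theta=\frac{v-v_*}{|v-v_*|}\cdot\sigma. \]
After a symmetrization that does not change $Q(f,f)$, the function $b$ vanishes for $\theta>\pi/2$. We assume throughout that
\begin{equation}\label{e:kernel}
C_b^{-1}\theta^{-2-2s}\le b(\cos\theta)\le C_b\theta^{-2-2s}\ \text{ on }(0,\pi/2],\qquad 0<s<1,\qquad -3<\gamma\le 2-2s.
\end{equation}
Let $\vv=\sqrt{1+|v|^2}$, and let $\|f\|_q=\|\vv^qf\|_{L^\infty}$ be the norm of the space $L^\infty_q$. We write $M_f$ for the Maxwellian with the same total mass, momentum and energy as $f$.

Silvestre and Snelson \cite{SS} proved, for $\gamma+2s\in[0,2]$, that a global smooth solution exists if $\|f_0-M\|_q$ is small, where $M$ is a Maxwellian and $q$ is large. When $\gamma\le0$, they also assume that $f_0$ decays faster than any power. We show that this norm only needs to be bounded, and that it is enough to have smallness in the weak topology.

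Fix an exponent $p$, sufficiently large depending on the constants in \eqref{e:kernel}. A second exponent $q_0\ge p$, depending only on $p$ and those constants, is defined in Section \ref{s:trend}. It equals $p$ when $\gamma>0$. A set $\cF$ of nonnegative measurable functions on $\T^3\times\R^3$ is \emph{rapidly decaying} if it is bounded in $L^\infty_q$ for every $q$. It is \emph{admissible} if it is bounded in $L^\infty_{q_0}$ and, in the single case $\gamma=0$, rapidly decaying. None of these bounds has to be small. Schwartz solutions and classical solutions are defined in Section \ref{s:data}.

\begin{thm}\label{t:main}
Let $\cF$ be admissible. Let $g$ be a Maxwellian or, more generally, any nonzero global Schwartz solution of \eqref{e:boltzmann} with $\sup_{t\ge0}\|g(t)\|_p<\infty$. For all $\eps,\tau>0$ there is $\delta>0$ with the following property. If $f_0\in\cF$ and
\begin{equation}\label{e:weakly-close}
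\|f_0-g(0)\|_{H^{-1}(\T^3\times\R^3)}<\delta,
\end{equation}
then \eqref{e:boltzmann} has a global classical solution $f$ with initial data $f_0$, and
\begin{equation}\label{e:aim}
\|f(t)-g(t)\|_p\le\eps\ \text{ for } t\ge\tau,\qquad \|f(t)-M_f\|_p\le C/t\ \text{ for } t>0.
\end{equation}
If also $\|f_0-g(0)\|_p<\delta$, the first inequality holds for all $t\geq0$. If $\gamma>0$ or $\cF$ is rapidly decaying, then $f$ is $C^\infty$ for $t>0$, and each of its derivatives is bounded in each $L^\infty_q$, uniformly for $t\ge\tau$.
\end{thm}

The $H^{-1}$ norm only serves to metrize weak-$*$ convergence on $\cF$. The second theorem involves no reference solution.

\begin{thm}\label{t:knudsen}
Assume $\gamma+2s\in[0,2]$. Let $m>0$ and let $\cF$ be admissible, and rapidly decaying if $\gamma\le0$. There is $\eps_0>0$ such that, if $f_0\in\cF$, $\iint f_0\ge m$ and $0<\eps\le\eps_0$, then \eqref{e:boltzmann} has a global classical solution with initial data $\eps f_0$. It is $C^\infty$ for $t>0$ and satisfies $\|f(t)-M_f\|_p\le C/t$.
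\end{thm}

Equivalently, the equation $f_t+v\cdot\nabla_xf=\mathrm{Kn}^{-1}Q(f,f)$ has a global smooth solution with data $f_0$ whenever the Knudsen number $\mathrm{Kn}$ is at least $1/\eps_0$. We also record a concrete case of Theorem \ref{t:main}.

\begin{cor}\label{c:homogeneous}
Assume $\gamma+2s\in[0,2]$. Let $\cF$ be admissible and let $g_0=g_0(v)\ge0$ be any nonzero Schwartz function. Every $f_0\in\cF$ sufficiently close to $g_0$ in $H^{-1}$ is the initial data of a global classical solution, which converges to a Maxwellian.
\end{cor}

Global solutions near a Maxwellian were first constructed in Sobolev spaces, in \cite{GS} and \cite{AMUXY}; see \cite{DLSS} for a space of lower regularity. Small perturbations in weighted $L^\infty$ spaces were treated in \cite{AMSY} for hard potentials, in \cite{SS} for $\gamma+2s\in[0,2]$, and in \cite{Cao} for soft potentials. Henderson, Snelson and Tarfulea \cite{HST25} covered all $\gamma\in(-3,0)$, with a finite rate of decay. Up to the values of the decay exponents, Theorem \ref{t:main} contains the main theorems of \cite{SS} and the global existence result of \cite{HST25}.

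For $\gamma\ge0$, He and Jiang \cite{HJ} proved that smooth global solutions are stable under perturbations that are small in weighted Sobolev norms. With angular cutoff, there are global solutions for data that is close in norm to a space homogeneous function \cite{AEP,GMM}. There are also cutoff solutions of large amplitude, provided that the relative entropy and an $L^1_xL^\infty_v$ norm of the perturbation are small \cite{DHWY}. Non-cutoff solutions near vacuum are known in the whole space \cite{Cha}, where dispersion is available.

All of these stability results require smallness in a strong topology. To see the difference, fix a small $\kappa>0$ and let
\[ f_0=\kappa^{-1}\one_E\,M, \]
where $E\subset\T^3\times\R^3$ is any measurable set that fills the proportion $\kappa$ of each cube of a grid. Theorem \ref{t:main} applies as soon as the grid is fine enough. However, if $M$ has unit mass, the $L^1$ distance from $f_0$ to $M$ is almost $2$ and the relative entropy is about $\log(1/\kappa)$. The mass density may vanish outside a set of measure $\kappa$, and $E$ may be nowhere dense.

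\subsection{Strategy for the proof}

The outline comes from \cite{SS}: conditional regularity and the trend to equilibrium reduce global existence to a question about a bounded interval of time. We answer that question by compactness, which requires three more ingredients.
\begin{enumerate}
\item \textbf{Short-time existence for large data} (Section \ref{s:short-time}). We construct Schwartz solutions in the whole range \eqref{e:kernel}, allowing vacuum.
\item \textbf{A lower bound} (Section \ref{s:lower}). An upper bound in $L^\infty_p$ and a lower bound on the \emph{total} mass imply $f\ge c$ on $\T^3\times B_1$ at positive times. Conditional regularity then turns weak convergence of the data into strong convergence of the solutions.
\item \textbf{Identification of the limit} (Section \ref{s:limits}). A classical solution that takes the value $g(0)$ in the weak sense coincides with $g$.
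\end{enumerate}

The second item is the main point. The lower bounds of \cite{IMS-lower} assume that the mass density is bounded below everywhere. Those of \cite{HST20} assume that $f_0$ is bounded below on a ball in phase space. Neither condition follows from \eqref{e:weakly-close}. We use a De Giorgi iteration in which the ellipticity of the collision operator is not known in advance, and is improved along with the lower bound. As a by-product, Corollary \ref{c:local} gives short-time classical solutions on the torus without the positivity assumption of \cite[Theorem 1.1]{HST25}, at the price of a larger decay exponent, and also for $\gamma\ge0$.

\subsection{Further results and limitations}

The numbers $\delta$ and $\eps_0$ depend on the bounds for $\cF$, and the proof does not make them explicit. We prove uniqueness only for Schwartz data; see \cite{HST25,DS} for results under weaker regularity assumptions. When $\gamma+2s<0$, global space homogeneous solutions are constructed in \cite{ISV}. Theorem \ref{t:main} applies to those that are Schwartz and bounded in $L^\infty_p$ uniformly in time. We do not study that bound here.

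\subsection{Notation}

Constants may always depend on $\gamma$, $s$, $C_b$ and $p$, unless we say otherwise. We set
\[ \cT=\partial_t+v\cdot\nabla_x,\qquad \omega_q=\vv^{-q},\qquad \rho_f=\int_{\R^3}f\dd v,\qquad \|f\|_{C^a_q}=\sup_{x,v}\vv^q\|f\|_{C^a(B_1(x,v))}. \]
As usual, $G'=G(v')$ and $G_*=G(v_*)$. Functions on $\T^3$ are identified with periodic functions on $\R^3$.

\section{Preliminaries}

\subsection{The initial data}\label{s:data}

A \emph{Schwartz solution} on $[0,T]$ is a nonnegative $C^\infty$ solution whose derivatives of every order belong to every $L^\infty_q$, uniformly in $t\in[0,T]$. It conserves total mass, momentum and energy, and its total entropy does not increase.

A \emph{classical solution} on $[0,T]$ with initial data $f_0$ is a nonnegative $C^2$ solution on $(0,T]\times\T^3\times\R^3$ with three properties: $\sup_t\|f(t)\|_p<\infty$; its derivatives up to order two are bounded in $L^\infty_p$ on $[\tau,T]$ for each $\tau>0$; and $f(t)\to f_0$ in distributions as $t\to0$. A solution of either kind is \emph{global} if it is one for every $T$.

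By truncation and mollification, any $0\le f_0\in L^\infty_p$ is the $L^2$ limit of nonnegative Schwartz functions $f_0^k$ such that, for every $q\geq 0$,
\begin{equation}\label{e:approx}
\|f_0^k\|_q\le2^q\|f_0\|_q,\qquad \limsup_{k\to\infty}\|f^k_0-\varphi\|_p\le\|f_0-\varphi\|_p\ \text{ for every Schwartz function }\varphi.
\end{equation}

\subsection{Conditional regularity}

We use two a priori estimates. In both, $D^k$ is any derivative of order at most $k$ in $(t,x,v)$.

\begin{thm}[Imbert--Silvestre \cite{IS22}]\label{t:IS}
Let $\gamma+2s\in[0,2]$ and let $f$ be a Schwartz solution on $[0,T]$ such that, for all $(t,x)$,
\begin{equation}\label{e:hydro}
0<m_0\le\rho_f\le M_0,\qquad\int f|v|^2\dd v\le E_0,\qquad\int f\log f\dd v\le H_0.
\end{equation}
Then $\|D^kf(t)\|_q\le C$ for $t\in(\tau,T]$. The constant depends on $k$, $q$, $\tau$ and the constants in \eqref{e:hydro}. If $\gamma\le0$, it also depends on upper bounds for the norms $\|f(0)\|_r$, $r\ge0$. It does not depend on $T$.
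\end{thm}

The conditions \eqref{e:hydro} follow from a bound on $\|f(t)\|_p$ together with
\begin{equation}\label{e:plateau}
f\ge c>0\quad\text{on }[0,T]\times\T^3\times B_1.
\end{equation}
The next result is the a priori estimate behind the smoothing statement in \cite[Theorem 1.1]{HST25}. It is needed only for very soft potentials and for finite rates of decay.

\begin{thm}[Henderson--Snelson--Tarfulea \cite{HST25}]\label{t:HST}
Let $\gamma<0$. For all $k,q$ there is $r=r(k,q)$ such that every Schwartz solution with \eqref{e:plateau} satisfies $\|D^kf(T)\|_q\le C$. The constant depends on $k$, $q$, $T$, $c$ and an upper bound for $\sup_{[0,T]}\|f(t)\|_r$.
\end{thm}

\subsection{Trend to equilibrium}\label{s:trend}

A bound in $L^\infty_p$ and \eqref{e:plateau} imply $f\ge C^{-1}e^{-C|v|^2}$ for $1\le t\le T$, with $C$ independent of $T$. This follows by applying, on time intervals of length one, \cite[Theorem 1.2]{HST20} if $\gamma<0$ and the main theorem of \cite{IMS-lower} if $\gamma\ge0$. The theorem of Desvillettes and Villani \cite{DV}, in the version for finite intervals stated in \cite[Theorem 2.4]{SS}, therefore gives the following.

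\begin{thm}\label{t:DV}
There are $k_1$ and $q_1\ge p$ with this property. If a Schwartz solution on $[0,T]$ satisfies \eqref{e:plateau} and $\|f(t)\|_{C^{k_1}_{q_1}}\le N$ for all $t$, then $\|f(t)-M_f\|_p\le C/t$. The constant depends on $c$ and $N$, but not on $T$.
\end{thm}

We set $q_0=p$ if $\gamma\ge0$. If $\gamma<0$, we let $q_0$ be the larger of $p$ and the exponent $r(\max(k_1,3),q_1+1)$ of Theorem \ref{t:HST}.

\subsection{Carleman decomposition}

By \cite[Sections 4 and 5]{S16}, there is $c_0>0$ such that
\begin{equation}\label{e:carleman}
Q(F,G)=L_FG+c_0(F*|\cdot|^\gamma)G,\qquad L_FG(v)=\mathrm{PV}\!\int_{\R^3}(G'-G)K_F(v,v')\dd v',
\end{equation}
where
\begin{equation}\label{e:K}
K_F(v,v+w)=|w|^{-3-2s}\int_{\xi\perp w,\ |\xi|\ge|w|}F(v+\xi)\,|\xi|^{\gamma+2s+1}\,\tilde b\dd\xi.
\end{equation}
Here $\tilde b=\tilde b(|w|/|\xi|)$ lies between two positive constants. The kernel is even in $w$. Exchanging the integrals, with $e$ on the unit circle of $\xi^\perp$, we get
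\begin{equation}\label{e:K2}
\int\Psi(w)K_F(v,v+w)\dd w=\int_{\R^3}F(v+\xi)|\xi|^{\gamma+2s}\int_{e\perp\xi}\int_0^{|\xi|}\Psi(re)\,\tilde b\,\frac{\mathrm dr}{r^{1+2s}}\dd e\dd\xi.
\end{equation}
Let $\Lambda_F=|F|*|\cdot|^{\gamma+2s}$, so that $\Lambda_F\le C\|F\|_p\vv^2$. For $a>2s$ and $\varrho>0$, \eqref{e:K2} gives
\begin{equation}\label{e:Kupper}
\int_{|w|>\varrho}|K_F|\dd w\le C\Lambda_F\varrho^{-2s},\qquad\int_{|w|\le\varrho}|w|^a|K_F|\dd w\le C_a\Lambda_F\varrho^{a-2s}.
\end{equation}

\subsection{Miscellaneous estimates for the collision operator}

The weak form of $Q$ is
\[ \int Q(F,G)\Phi\dd v=\iiint|v-v_*|^\gamma\, b\,F_*G\,(\Phi'-\Phi)\dd\sigma\dd v_*\dd v. \]
It gives $\int Q(F,G)\dd v=0$ and, with $c_1=\int b\sin^2(\theta/2)\dd\sigma$,
\begin{equation}\label{e:J}
\int Q(F,G)\vv^2\dd v=\cJ(F,G):=c_1\iint F_*G\,|v-v_*|^\gamma(|v_*|^2-|v|^2)\dd v_*\dd v.
\end{equation}
We say that $\Phi$ has \emph{frequency} $\beta$ if $|D^i_v\Phi|\le\beta^i$ for $i=0,1,2$. Let $z=\beta|v-v_*|$. For fixed $\theta$, the mean of $v'-v$ is $\sin^2(\theta/2)(v_*-v)$. So the mean of $\Phi'-\Phi$ has size at most $C\min(1,(z+z^2)\theta^2)$. Integrating in $\theta$, we obtain
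\begin{equation}\label{e:weak}
\Big|\int Q(F,G)\Phi\dd v\Big|\le C\int|G|\,\big(|F|*|\cdot|^\gamma+\beta^{2s}\Lambda_F\big)\dd v.
\end{equation}

We call $F\geq0$ \emph{$\lambda$-elliptic} at $v$ if there is $\Xi\subset\mathbb S^2$ with $|\Xi|\ge\lambda$ such that $K_F(v,v+re)\ge\lambda r^{-3-2s}$ for $e\in\Xi$ and $0<r\le\lambda$. This is the cone condition of \cite{S16}. We need to know that $\lambda$ degenerates at most polynomially.

\begin{lemma}\label{l:cone}
Let $R\ge1$ and $\ell,\mu\in(0,1]$. If $F\ge\ell\one_S$ with $S\subset B_R$ and $|S|\ge\mu$, then $F$ is $c_R\ell\mu^2$-elliptic at every $v\in B_R$.
\end{lemma}
\begin{proof}
The set $S'=\{\xi\in S-v:|\xi|\ge c\mu^{1/3}\}$ has measure at least $\mu/2$. On it, $|\xi|^{\gamma+2s+1}\ge c_R|\xi|^3\ge c_R\mu$. The area of $S'\cap e^\perp$ is at most $\pi R^2$, and its integral over $e\in\mathbb S^2$ is $2\pi\int_{S'}|\xi|^{-1}\dd\xi\ge c_R\mu$. Hence this area is at least $c_R\mu$ for a set of directions of measure at least $c_R\mu$. Now use \eqref{e:K}.
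\end{proof}

In particular, suppose that $F\ge0$, $\|F\|_p\le N$ and $\rho_F\ge\eta$. Then $F$ is $\lambda$-elliptic in $B_R$, with $\lambda$ depending only on $N$, $\eta$ and $R$.

\subsection{Coercivity and velocity averages}

Let $\cE(F)=\iint(F'-F)^2K_F\dd v'\dd v$. By \eqref{e:carleman},
\[ 2fQ(f,f)=Q(f,f^2)-\int(f'-f)^2K_f\dd v'+c_0(f*|\cdot|^\gamma)f^2. \]
Thus a classical solution with $\|f(t)\|_p\le N$ satisfies
\begin{equation}\label{e:energy}
\int_0^T\!\!\int_{\T^3}\cE(f)\dd x\dd t\le C_{N,T}.
\end{equation}
The coercivity estimate of \cite{ADVW} (see also \cite{IS20,CS}) says that $\|F\|^2_{H^s(B_R)}\le C_{N,\eta,R}(1+\cE(F))$ if $F\geq0$, $\|F\|_p\le N$ and $\rho_F\ge\eta$.

Fix an even mollifier $\phi\ge0$ supported in $B_1$. Write $h_\eps=h*_v\phi_\eps$ and $h_{\eps,\kappa}=h_\eps*_x\phi_\kappa$. For $F\ge0$ with $\|F\|_p\le N$, and $\eps\le1$, coercivity gives
\begin{equation}\label{e:coercive}
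\|F-F_\eps\|_{L^1(B_R)}\le
\begin{cases} C_{N,\eta,R}\,\eps^s(1+\cE(F))^{1/2}&\text{if }\rho_F\ge\eta,\\ 2\eta&\text{if }\rho_F<\eta.\end{cases}
\end{equation}

Regularity in $x$ will come from a variant of the averaging lemma of \cite{GLPS}. It involves no ellipticity.

\begin{lemma}\label{l:averaging}
Let $h\in L^1\cap L^2(\R\times X\times\R^3)$, where $X=\T^3$ or $\R^3$, and let $\eps>0$. Assume that $|\iiint h\,\cT\Phi|\le A(\eps\beta)^2$ for every test function $\Phi$ of frequency $\beta\ge1/\eps$. Then, for $\kappa>0$ and $R\ge1$, we can write $h_\eps-h_{\eps,\kappa}=h^{(1)}+h^{(2)}$ with
\[ \|h^{(1)}\|_{L^1}\le CR^3A\kappa/\eps,\qquad\|h^{(2)}\|_{L^2}\le CR^{-1/2}\|h\|_{L^2}. \]
\end{lemma}
\begin{proof}
For $j\ge0$, let $\kappa_j=2^{-j}\kappa$, $R_j=2^{j/4}R$ and $\tau_j=R_j\kappa_j/\eps$. Let $P_jh=h_{\eps,\kappa_{j+1}}-h_{\eps,\kappa_j}$, so that $h_\eps-h_{\eps,\kappa}=\sum_jP_jh$. Define
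\[ h^j(t,x,v)=\fint_0^{\tau_j}h(t-\tau,x-\tau v,v)\dd\tau,\qquad h^{(1)}=\sum_jP_j(h-h^j),\qquad h^{(2)}=\sum_jP_jh^j. \]

Take the Fourier transform in $(t,x)$, with dual variables $(k_0,k)$. Then $\widehat{h^j}=\mathfrak m\hat h$, where $|\mathfrak m|\le\min(1,2/(\tau_j|k_0+k\cdot v|))$. By Cauchy--Schwarz,
\[ |(\mathfrak m\hat h)*_v\phi_\eps|^2\le(|\mathfrak m|^2*_v\phi_\eps)(|\hat h|^2*_v\phi_\eps)\le\frac C{\tau_j\eps|k|}\,|\hat h|^2*_v\phi_\eps. \]
The symbol of $\phi_{\kappa_{j+1}}-\phi_{\kappa_j}$ is bounded by $C(\kappa_j|k|)^{1/2}$. Therefore $\|P_jh^j\|_{L^2}\le CR_j^{-1/2}\|h\|_{L^2}$.

Next, let $\Psi$ be a test function with $|\Psi|\le1$, and let $\Phi^\tau(t,x,v)=(P_j\Psi)(t+\tau,x+\tau v,v)$. For $0\le\tau\le\tau_j$, the function $\Phi^\tau/C$ has frequency $R_j/\eps$. Since $\partial_\tau\Phi^\tau=\cT\Phi^\tau$,
\[ \Big|\iiint\Psi\,P_j(h-h^j)\Big|=\Big|\fint_0^{\tau_j}\!\!\iiint h\,(\Phi^0-\Phi^\tau)\Big|\le C\tau_jAR_j^2=C2^{-j/4}R^3A\kappa/\eps. \]
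Both bounds are summable in $j$.
\end{proof}

\section{Short-time existence}\label{s:short-time}

\begin{prop}\label{p:short-time}
Every nonnegative Schwartz function $f_0$ is the initial data of a Schwartz solution on some interval $[0,T_1]$. The time $T_1$ depends on upper bounds for finitely many Schwartz seminorms of $f_0$. Moreover, every Schwartz solution satisfies
\begin{equation}\label{e:riccati}
\frac{\mathrm d}{\mathrm dt}\|f(t)\|_q\le C_q\|f(t)\|_p\|f(t)\|_q\qquad\text{for all }q\ge p\text{ and almost every }t.
\end{equation}
\end{prop}

Local existence with polynomial weights is proved in \cite{HST25} for $\gamma<0$, and in \cite{HJ,LLX} for hard potentials with a lower bound on the mass density. The estimate \eqref{e:riccati} is contained in a theorem of Golding, Henderson and Silvestre \cite{GHS}, who also suggested using it to construct solutions for hard potentials. Barriers of this type go back to \cite{IMS-decay}. We give a full proof because we need versions for a truncated operator and for derivatives.

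\subsection{The construction of an approximate problem}

For $n\ge p$, let $\chi_n(r)=\min(1,nr)^2\one_{r\le n}$. Define $K^n_F$ by inserting the factor $\chi_n(|w|)\one_{|\xi|\le4n}$ in \eqref{e:K}. Let $\Gamma_n(\xi)=c_0|\xi|^\gamma\one_{|\xi|\le n}$ and
\[ Q_n(F,G)=\int(G'-G)K^n_F\dd v'+(F*\Gamma_n)G. \]
We allow $n=\infty$, with $Q_\infty=Q$. The bounds \eqref{e:Kupper} hold uniformly in $n$. Since $Q_n$ commutes with translations, it obeys the Leibniz rule.

For finite $n$, the kernels are integrable and only involve velocities within distance $4n$ of $v$. Hence
\[ \|Q_n(F,G)\|_q\le C_{n,q}\min(\|F\|_0\|G\|_q,\|F\|_q\|G\|_0). \]
Picard iteration along characteristics gives a solution of
\begin{equation}\label{e:approximate}
\cT f=Q_n(f,f),\qquad f(0)=f_0.
\end{equation}
By Gr\"onwall's lemma and induction on the number of derivatives, it stays in the Schwartz class as long as it is bounded. It is nonnegative, because $Q_n(f,f)$ is a positivity preserving bilinear term minus a bounded multiple of $f$.

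\subsection{Uniform upper bounds}

Given $\eta\in(0,1/5]$, let $\cI=\cI(v)$ be the ball $\{|v'|\le\eta|v|\}$ if $|v|\ge1$, and the empty set otherwise. Suppose that $v'\in\cI$, $\xi\perp v'-v$ and $|\xi|\ge|v'-v|$. Then $|\xi|\ge\frac45|v|$ and
\[ |v+\xi|^2=|v|^2+2v'\cdot\xi+|\xi|^2\ge|v|^2+|\xi|^2/2. \]
For $q\ge6$, it follows that $\omega_q(v+\xi)\le8\,\omega_q(v)\vv^6|\xi|^{-6}$. Since $\gamma+2s\le2$, \eqref{e:K} gives
\begin{equation}\label{e:inner}
K^n_{\omega_q}(v,v')\le C|v|^\gamma\omega_q(v)\quad\text{for }v'\in\cI,\qquad\text{with $C$ independent of $p$, $q$ and $n$.}
\end{equation}
For $F\ge0$, define
\[ \cM_qF(v)=\int_{\R^3\setminus\cI}(\omega_q'-\omega_q)K^n_F\dd v'+\int_\cI F'K^n_{\omega_q}\dd v'+(F*\Gamma_n)\,\omega_q. \]

\begin{lemma}\label{l:barrier}
If $p$ is large enough, then for each $q\ge p$ there is $\eta=\eta_q$ such that $\cM_qF\le C_q\|F\|_p\,\omega_q$ for all $n\in[p,\infty]$. If $n=\infty$ and $|v|\ge1$, then also
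\begin{equation}\label{e:good-sign}
\cM_qF\le|v|^\gamma\omega_q\Big(C_q\|F\|_p|v|^{3-p}-\int_\cI F\Big).
\end{equation}
\end{lemma}
\begin{proof}
We take $p\ge32$. For $|v|<1$, the claim follows from \eqref{e:Kupper}. Fix $|v|\ge1$ and write $F=F_1+F_2$, with $F_1=F\one_\cI$. Note that $\cM_q$ is linear.

For $-3<\kappa\le2$, we have $F_2*|\cdot|^\kappa(v)\le C_{\eta,\kappa}\|F\|_p|v|^{\kappa+3-p}$. Outside $\cI$, we have $\omega_q'\le C_{q,\eta}\omega_q$. Thus \eqref{e:Kupper} with $\varrho=|v|/2$ gives $\cM_qF_2\le C_{q,\eta}\|F\|_p|v|^{\gamma+3-p}\omega_q$.

For the first term of $\cM_qF_1$ we use \eqref{e:K2}. If $v+\xi\in\cI$ and $e\perp\xi$, then $\frac45|v|\le|\xi|\le\frac65|v|$ and $|v\cdot e|\le\eta|v|$. In particular, $v\pm re\notin\cI$. Let $y=r/\vv\le2$ and $z=v\cdot e/\vv\in[-\eta,\eta]$. Then $\omega_q(v\pm re)=(1+y^2\pm2zy)^{-q/2}\omega_q(v)$, so
\[ \frac{\omega_q(v+re)+\omega_q(v-re)}{2\omega_q(v)}-1\le(1+y^2)^{-q/2}-1+C_q\eta^2y^2\le-\tfrac12\big(1-(1+y^2)^{-q/2}\big). \]
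The last inequality holds for small $\eta=\eta_q$, because $1-(1+y^2)^{-q/2}\ge y^2/5$. Hence the first term of $\cM_qF_1$ is nonpositive. If $|v|>2n$, the other two terms vanish and we are done.

Let $|v|\le2n$. We keep only the range $p^{-1/2}\le y\le2p^{-1/2}$. There $1/n\le r\le|v|/2$, so the truncation has no effect, and $1-(1+y^2)^{-q/2}\ge1-2^{-1/2}$. Using \eqref{e:inner} for the second term, we get
\[ \cM_qF_1\le(-cp^s+C)\,|v|^\gamma\omega_q\int F_1, \]
where $c$ and $C$ do not depend on $p$ or $q$. We choose $p$ so that $cp^s\ge C+1$.
\end{proof}

We use the maximum principle in the following form. Let $h$ be a vector valued function with the regularity and decay of a Schwartz solution, and let $A(t)=\||h(t)|\|_p$. Then $A$ is Lipschitz. At almost every time with $A>0$, at a point where $|h|=A\omega_p$, we have
\begin{equation}\label{e:max}
\dot A\,\omega_p=\nu\cdot\cT h,\qquad\nu=h/|h|.
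\end{equation}
The same holds with $q$ in place of $p$.

Apply this to $h=f$, with $A=\|f\|_q$. Since $0\le f\le A\omega_q$, at the maximum point we have $Q_n(f,f)\le A\cM_qf$. This proves \eqref{e:riccati}, both for \eqref{e:boltzmann} and for \eqref{e:approximate}. Consequently, if $\|f_0\|_p\le N_0$ and $T_0=c/N_0$, then
\begin{equation}\label{e:T0}
\|f(t)\|_p\le2N_0,\qquad\|f(t)\|_q\le C_q\|f_0\|_q\qquad\text{for }t\le T_0,\ q\ge p.
\end{equation}

\subsection{Propagation of regularity}

From now on $\eta=\eta_p$. Fix $a\in(\max(1,2s),2)$. For $q\ge p$, and $F,G$ of any sign, \eqref{e:Kupper} and \eqref{e:inner} give
\begin{equation}\label{e:bilinear}
\Big|Q_n(F,G)-\int_\cI G'K^n_F\Big|\le C_q\|F\|_p\|G\|_{C^a_{q+2}}\omega_q,\qquad\int_\cI|G'K^n_F|\le C\|F\|_{q+2}\|G\|_p\,\omega_q.
\end{equation}

To avoid a loss of derivatives without using ellipticity, we borrow a device of Oleinik for degenerate parabolic equations \cite{OR}. By Taylor's formula, every nonnegative function satisfies
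\begin{equation}\label{e:glaeser}
|\nabla_{x,v}f|^2\le Cf\,\|f\|_{C^2_p}\,\omega_p.
\end{equation}

\begin{lemma}\label{l:derivatives}
There is $T_1\in(0,T_0]$, depending on finitely many seminorms of $f_0$, such that the solutions of \eqref{e:approximate} are bounded in every $C^k_q$ on $[0,T_1]$, uniformly in $n$.
\end{lemma}
\begin{proof}
Let $k\ge3$, let $h$ be the vector of all derivatives of $f$ of order $k$ in $(x,v)$, and let $A=\||h|\|_p$. Writing $\partial^j$ for any derivative of order $j$, and omitting binomial coefficients,
\[ \cT h=O(|h|)+Q_n(f,h)+Q_n(h,f)+\sum_{j=1}^{k-1}Q_n(\partial^jf,\partial^{k-j}f). \]
We evaluate this at the point in \eqref{e:max}. Define
\[ \cD=\int_{\R^3\setminus\cI}(A\omega_p'-\nu\cdot h')K^n_f\dd v', \]
whose integrand is nonnegative. We have $\nu\cdot(h'-h)=A(\omega_p'-\omega_p)-(A\omega_p'-\nu\cdot h')$. Hence, by \eqref{e:bilinear},
\begin{equation}\label{e:top}
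\nu\cdot[Q_n(f,h)+Q_n(h,f)]\le A\cM_pf-\cD+C\|f\|_{C^2_{p+2}}A\omega_p.
\end{equation}
The terms with $j\ge2$ are estimated directly by \eqref{e:bilinear}.

It remains to treat $Q_n(\partial f,u)$ with $u=\partial^{k-1}f$. Let $\varrho=\frac12\vv^{-1/(1-s)}$ and $p_1=p+2+2s/(1-s)$. By \eqref{e:Kupper} and \eqref{e:inner},
\[ |Q_n(\partial f,u)|\le|Y|+C\|f\|_{C^1_{p_1}}\|u\|_{p_1}\omega_p,\qquad Y=\int_{|w|\le\varrho}\big(u(v+w)-u(v)-w\cdot\nabla_vu(v)\big)K^n_{\partial f}\dd w. \]
We write $Y$ using \eqref{e:K2}. Fix $\xi$ and $e$, and put $r_0=\min(\varrho,|\xi|)$, $\mu(r)=\chi_n(r)r^{-1-2s}$ and $\bar\mu(r)=\int_r^{r_0}\mu$. A direct computation, separating $r<1/n$ from $r>1/n$, gives $\int_0^{r_0}\bar\mu^2/\mu\le Cr_0^{2-2s}$. The components of $\nabla_vu$ are components of $h$. So the integral in $r$ is bounded by
\[ C\int_0^{r_0}|h(v+re)-h(v)|\,\bar\mu\dd r\le C\varrho^{1-s}\Big(\int_0^{r_0}|h(v+re)-h(v)|^2\mu\dd r\Big)^{1/2}. \]
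Now use \eqref{e:glaeser}, Cauchy--Schwarz in $(\xi,e)$, and $\varrho^{2-2s}\Lambda_{\omega_p}\le C$. We get
\[ |Y|^2\le C\|f\|_{C^2_p}\int_{|w|\le\varrho}|h'-h|^2K^n_f\dd w. \]
Since $|h'|\le A\omega_p'$, we have $|h'-A\omega_p'\nu|^2\le2A\omega_p'(A\omega_p'-\nu\cdot h')$. For $|w|\le\varrho$, this implies
\[ |h'-h|^2\le CA\omega_p(A\omega_p'-\nu\cdot h')+CA^2\omega_p^2|w|^2. \]
Thus $|Y|^2\le C\|f\|_{C^2_p}(A\omega_p\cD+\|f\|_pA^2\omega_p^2)$. By Young's inequality, the sum of all the terms $|Y|$ is at most $\cD+C_k\|f\|_{C^2_p}A\omega_p$. Together with \eqref{e:top} and Lemma \ref{l:barrier}, this gives
\begin{equation}\label{e:A}
\dot A\le C_k\Big((1+\|f\|_{C^2_{p_1}})A+\|f\|_{C^1_{p_1}}\|f\|_{C^{k-1}_{p_1}}+\sum_{j=2}^{k-1}\|f\|_{C^j_{p_1}}\|f\|_{C^{k-j+a}_{p_1}}\Big).
\end{equation}

Let $0\le i\le j<k$, with $j$ real. Interpolation on unit balls gives
\begin{equation}\label{e:interpolation}
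\|f\|_{C^j_q}\le C(1+A)^{\frac{j-i}{k-i}},
\end{equation}
where $C$ depends on $\|f\|_{C^i_{q'}}$ for $q'=q(k-i)/(k-j)$. Take first $k=3$ and $i=0$. By \eqref{e:T0}, we get $\dot A\le C(1+A)^2$, which determines $T_1$. On $[0,T_1]$, all the norms $\|f\|_{C^2_q}$ are then bounded, by \eqref{e:interpolation}. For $k\ge4$ we take $i=2$. Each product in the sum in \eqref{e:A} is at most $C(1+A)^{(k+a-4)/(k-2)}$. So $\dot A\le C(1+A)$, and $A$ is bounded on the same interval. Finally, \eqref{e:interpolation} provides all the weights.
\end{proof}

\subsection{Convergence of approximate solutions}

By \eqref{e:approximate} and \eqref{e:bilinear}, the bounds of Lemma \ref{l:derivatives} extend to time derivatives. So a subsequence of the approximate solutions converges, with all derivatives and all weights, as $n\to\infty$. By \eqref{e:bilinear} and dominated convergence in \eqref{e:K2}, the limit solves \eqref{e:boltzmann}. This proves Proposition \ref{p:short-time}.

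\section{Lower bounds}\label{s:lower}

\begin{thm}\label{t:lower}
Let $f$ be a Schwartz solution on $[0,T]$ with $\|f(t)\|_p\le N$ for all $t$, and with total mass at least $m>0$. Then $f(T,\cdot,\cdot)\ge c$ on $\T^3\times B_1$, where $c>0$ depends only on $N$, $m$ and $T$.
\end{thm}

A lower bound on a ball of velocities of radius $r$ gives an ellipticity constant that is only a power of $r$. To start a De Giorgi iteration at scale $r$, we therefore need the set where $f$ is small to have relative measure $r^\alpha$, with $\alpha$ large. The energy estimate gives this with a small $\alpha$. We raise $\alpha$ in finitely many steps, by using the ellipticity that comes from distant velocities.

\subsection{One step of the De Giorgi iteration}

De Giorgi's method was combined with averaging lemmas in \cite{GIMV}, and applied to the Boltzmann equation in \cite{IS20}. In the next lemma the operator may degenerate on a set $E$. In addition, there is a set of times at which neither ellipticity nor smallness is assumed.

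\begin{lemma}\label{l:DG}
Let $u,F\ge0$ be smooth on $[-1,0]\times\R^3\times\R^3$ and Schwartz in $v$. Assume that $\cT u=Q(F,u)$, and that $F*|\cdot|^\gamma+\Lambda_F\le\Lambda$ for $v\in B_1$. There are $c,C>0$ depending on $\Lambda$, and $J,\vartheta>0$ depending only on $s$, such that the following holds.

Let $\varrho,\ell,\lambda\in(0,1]$ and $0<d<\min(\varrho,\ell)$. Let $I\subset[-1,0]$ satisfy $|[-1,0]\setminus I|\le cd^3$, and write $\cC_\varrho=(I\cap[-\varrho,0])\times B_\varrho\times B_\varrho$. Suppose that $F(t,x,\cdot)$ is $\lambda$-elliptic in $B_1$ for all $(t,x)\in(I\cap[-\varrho,0])\times B_\varrho$ outside a measurable set $E$, and that
\[ |\{u<\ell\}\cap\cC_\varrho|+|E|\le U. \]
Then
\begin{align}
|\{u(t)<\ell-d\}\cap(B_{\varrho-d}\times B_{\varrho-d})|&\le Cd^{-4}U\quad\text{for every }t\in[-\varrho+d,0],\label{e:DG1}\\
|\{u<\ell-d\}\cap\cC_{\varrho-d}|&\le C(\lambda d)^{-J}U^{1+\vartheta}.\label{e:DG2}
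\end{align}
\end{lemma}
\begin{proof}
Choose $t_0\in I\cap[-\varrho,-\varrho+d]$ with $|\{u(t_0)<\ell\}\cap(B_\varrho\times B_\varrho)|\le2U/d$. Let $\zeta(x,v)\in[0,1]$ be supported in $B_\varrho\times B_\varrho$ and equal to $1$ on $B_{\varrho-d}\times B_{\varrho-d}$, with $|D^i\zeta|\le Cd^{-i}$. By \eqref{e:Kupper}, $|v\cdot\nabla_x\zeta|+|L_F\zeta|\le C_1d^{-2}$ for $v\in B_1$, with $C_1\geq1$. Let $c=1/(3C_1)$ and
\[ \psi=(\ell-d/3)\zeta-C_1d^{-2}\,\big|[-1,t]\setminus I\big|,\qquad G=(\psi-u)_+,\qquad W=G^2. \]
Then $\cT\psi-L_F\psi\le C_1d^{-2}\one_I(t)$ for $v\in B_1$. We have $G\le1$, and $G>0$ only where $u<\ell$ and $\zeta>0$. On the sets in \eqref{e:DG1} and \eqref{e:DG2}, we have $G\ge d/3$.

\emph{Energy estimate.} Let $\cD=\int(G'-G)^2K_F\dd v'$. The function $\varphi=\psi-u$ satisfies
\[ 2G(\varphi'-\varphi)\le2G(G'-G)=W'-W-(G'-G)^2. \]
Since $\cT u\ge L_Fu$ and $L_FW\le Q(F,W)$, it follows that
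\[ \cT W=Q(F,W)+S_+-S_-,\qquad S_+=2C_1d^{-2}G\one_I,\qquad S_-\ge\cD. \]
Integrate over $[t_0,t]\times\R^6$ and recall that $\int Q(F,W)\dd v=0$. We get
\begin{equation}\label{e:DGenergy}
\sup_{t\in[t_0,0]}\iint W(t)+\int_{t_0}^0\!\iint(S_++S_-)\le V:=Cd^{-2}U.
\end{equation}
This proves \eqref{e:DG1}.

The left side of \eqref{e:DG2} is at most $U$. So, by increasing $C$ and $J$, we may assume that $V\le c'(\lambda d)^{J'}$ for any fixed $c'$ and $J'$.

\emph{Velocity average.} By \eqref{e:weak} and \eqref{e:DGenergy}, Lemma \ref{l:averaging} applies to $h=W\one_{[t_0,0]}$, with $\eps=1$ and $A=CV$. Also $\|h\|^2_{L^2}\le V$. Take $\kappa=V^{1/6}$ and $R=V^{-1/24}$, so that
\[ \|h^{(1)}\|_{L^1}+\|h^{(2)}\|_{L^2}^2\le CV^{1+1/24}. \]
Let $\overline W(t,x)=\int h\dd v$. Then
\[ \overline W=\overline W*_x\phi_\kappa+\int_{B_2}(h^{(1)}+h^{(2)})\dd v,\qquad\overline W*_x\phi_\kappa\le C\kappa^{-3}V=CV^{1/2}. \]
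With $\mu=V^{1/72}$, Chebyshev's inequality gives $|\{\overline W>\mu\}|\le C\mu^{-2}V^{1+1/24}=CV^{1+1/72}$.

\emph{Conclusion.} We split the set in \eqref{e:DG2} into three parts, according to $(t,x)$. The part where $\overline W>\mu$ has measure at most $CV^{1+1/72}$. The part where $\overline W\le\mu$ and $(t,x)\in E$ has measure at most $9d^{-2}\mu|E|\le CV^{1+1/72}$.

At a point $(t,x,v)$ of the remaining part, $F$ is $\lambda$-elliptic and $|\{v':G'>d/6\}|\le36\mu/d^2$. Define $r$ by $\lambda r^3=216\mu/d^2$. The smallness of $V$ ensures that $r\le\lambda$. The cone of ellipticity at $v$, truncated at radius $r$, has measure at least $\lambda r^3/3=72\mu/d^2$. So $G'\le d/6$ on at least half of it, and
\[ \cD\ge cd^2\lambda^2r^{-2s}. \]
By \eqref{e:DGenergy}, this part has measure at most $C(\lambda d)^{-2}r^{2s}V$. We obtain \eqref{e:DG2} with $\vartheta=s/108$.
\end{proof}

\subsection{Strong compactness}

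For the rest of this section, $f_n$ is a sequence of solutions as in Theorem \ref{t:lower}, with the same $N$, $m$ and $T$. Constants may depend on these three numbers.

\begin{lemma}\label{l:compact}
A subsequence of $f_n$ converges in $L^1([0,T]\times\T^3\times\R^3)$ to a function $f\not\equiv0$. For $\eta,R>0$ and $|y|,|w|\le r\le1$,
\begin{equation}\label{e:translations}
\iint_{\{\rho_f>2\eta\}}\int_{B_R}|f(t,x+y,v+w)-f(t,x,v)|\dd v\dd x\dd t\le C_{\eta,R}\,r^{s/32}.
\end{equation}
\end{lemma}

Strong compactness is a known feature of the non-cutoff equation \cite{AV}. We need the rate as well.

\begin{proof}
By \eqref{e:weak}, Lemma \ref{l:averaging} applies to $f_n\one_{[0,T]}$ with $A=C\eps^{-2}$. Take there $\kappa=\eps^7$ and $R=1/\eps$. Using the decay of $f_n$ for $|v|>\eps^{-1/6}$, we find
\begin{equation}\label{e:x-regularity}
\|(f_n)_\eps-(f_n)_{\eps,\eps^7}\|_{L^1}\le C\eps^{1/4}.
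\end{equation}
For fixed $\eps$, the functions $(f_n)_{\eps,\eps^7}$ are uniformly Lipschitz in $(t,x,v)$, by the equation and \eqref{e:weak}. By \eqref{e:energy}, \eqref{e:coercive} and \eqref{e:x-regularity}, they approximate $f_n$ in $L^1$ as $\eps\to0$, uniformly in $n$. This gives compactness, and the limit has integral at least $mT$.

Now let $\eps=r^{1/8}$. Translation by $(y,w)$ changes $(f_n)_{\eps,\eps^7}$ by at most $Cr\eps^{-7}$ in $L^1$. By \eqref{e:x-regularity}, it changes $(f_n)_\eps$, and hence $\rho_{f_n}$, by at most $Cr^{1/32}$. So the set where $\rho_{f_n}(t,x)>2\eta$ and $\rho_{f_n}(t,x+y)<\eta$ has measure at most $C_\eta r^{1/32}$. On the rest of $\{\rho_{f_n}>2\eta\}$, the first case of \eqref{e:coercive} applies at both $x$ and $x+y$. With \eqref{e:energy}, this proves \eqref{e:translations} for $f_n$. Fatou's lemma gives it for $f$.
\end{proof}

We pass to this subsequence, and assume also that $f_n\to f$ and $\rho_{f_n}\to\rho_f$ almost everywhere. We extend $f$ by zero for $t\notin[0,T]$.

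\subsection{Positivity on an open set}

For $z=(t,x,v)$ and $r\le1$, let $z_\tau=(t+r^{2s}\tau,\,x+r^{2s}\tau v,\,v)$. When $r^{2s}<t\le T$, define for $\tau\in[-1,0]$
\begin{equation}\label{e:rescale}
u_n^{z,r}(\tau,y,w)=N^{-1}f_n\big(z_\tau+(0,r^{1+2s}y,rw)\big).
\end{equation}
This function solves $\cT u=Q(F,u)$ in the variables $(\tau,y,w)$, with $F=Nr^{3+\gamma+2s}u$. At corresponding points,
\[ K_F=r^{3+2s}K_{f_n},\qquad\Lambda_F=\Lambda_{f_n},\qquad F*|\cdot|^\gamma=r^{2s}f_n*|\cdot|^\gamma. \]
Thus $\lambda$-ellipticity passes from $f_n$ to $F$. For bounded $v$, the constant $\Lambda$ in Lemma \ref{l:DG} is independent of $n$, $z$ and $r$.

Let $\Theta_{\ell,r}(z)$ be the proportion of $B_{r^{1+2s}}(x)\times B_r(v)$ on which $f(t,\cdot,\cdot)<\ell$. Note that the set $\{f>\ell\}$ is bounded, by the decay of $f$.

\begin{lemma}\label{l:density}
Let $\alpha>0$.
\begin{enumerate}
\item[(a)] For every $\ell>0$, $r^{-\alpha}\Theta_{\ell,r}\to0$ in measure on $\{f>\ell\}$ as $r\to0$.
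\item[(b)] If $|\{f>\ell\}|>0$, then for every small enough $r$ there is $z\in\{f>\ell\}$ such that, for all large $n$,
\[ \big|\{u^{z,r}_n<\ell/N\}\cap([-\tfrac12,0]\times B_{1/2}\times B_{1/2})\big|\le r^\alpha. \]
\end{enumerate}
\end{lemma}
\begin{proof}
For $\ell'>\ell$, \eqref{e:translations} shows that the integral of $\Theta_{\ell,r}$ over $\{f>\ell',\ \rho_f>2\eta\}$ is $O(r^{s/32})$. These sets exhaust $\{f>\ell\}$ up to a null set, so (a) holds for $\alpha=s/64$. It is now enough to show that (a) for one value $\alpha$ implies both (b) for $\alpha$ and (a) for $(1+\vartheta)\alpha$.

Fix $0<\ell<\ell'<N$ and $\mu>0$. Write $Z_{t,x}$ for the section of a set $Z$ at $(t,x)$, and let
\[ S=\{f>\ell'\},\qquad S^\mu=\{(t,x,v)\in S:|S_{t,x}|>2\mu\}. \]
As $\ell'\downarrow\ell$ and $\mu\downarrow0$, the sets $S^\mu$ exhaust $\{f>\ell\}$ up to a null set. So we may work on $S^\mu$, and assume $|S^\mu|>0$.

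\emph{Step 1: ellipticity near most points.} By (a) at level $\ell'$, there are positive numbers $\delta_r\to0$ such that the sets $Z^r=\{z\in S:\Theta_{\ell',r}(z)\le\delta_rr^\alpha\}$ satisfy $|S\setminus Z^r|\to0$. Let
\[ Y^r=\{(t,x,v)\in Z^r:|Z^r_{t,x}|>\mu\}. \]
By Fubini's theorem, $|S^\mu\setminus Y^r|\to0$.

Let $(t,x,v)\in Y^r$ and $\eta=\ell'\mu/4$. If $\rho_f(t,y)<2\eta$, then
\[ \fint_{Z^r_{t,x}}\fint_{B_r(\tilde v)}\one_{\{f(t,y,w)\ge\ell'\}}\dd w\dd\tilde v\le\frac{\rho_f(t,y)}{\ell'\mu}<\frac12. \]
On the other hand, the left side is always at most $1$, and its mean over $y\in B_{r^{1+2s}}(x)$ is at least $1-\delta_rr^\alpha$. Therefore
\begin{equation}\label{e:cell}
\rho_f(t,\cdot)<2\eta\quad\text{on a proportion at most }2\delta_rr^\alpha\text{ of }B_{r^{1+2s}}(x).
\end{equation}
The point is that $\eta$ does not depend on $r$.

\emph{Step 2: most characteristics lie in $Y^r$ most of the time.} The maps $z\mapsto z_\tau$ preserve measure and tend to the identity as $r\to0$. So they change $S^\mu$ by a set of measure $o(1)$, uniformly in $\tau\in[-1,0]$. Let $I(z)=\{\tau\in[-1,0]:z_\tau\in Y^r\}$. Then
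\begin{equation}\label{e:times}
\int_{S^\mu}\big|[-1,0]\setminus I(z)\big|\dd z\to0.
\end{equation}
Let $d=(\ell'-\ell)/(2N)<1/2$. Call $z\in S^\mu$ \emph{good} if $t>r^{2s}$ and $|[-1,0]\setminus I(z)|\le cd^3$. The set of points of $S^\mu$ that are not good has measure $o(1)$.

\emph{Step 3: improvement.} For good $z$, apply Lemma \ref{l:DG} to $u_n^{z,r}$, with $\varrho=1$, $I=I(z)$ and level $\ell/N+d<\ell'/N$. Let $E$ be the subset of $I(z)\times B_1$ that corresponds to $\{\rho_{f_n}<\eta\}$. By Lemma \ref{l:cone}, $\lambda$ is independent of $n$, $z$ and $r$. By the definition of $Z^r$, \eqref{e:cell} and the convergence almost everywhere, we can take $U=C\delta_rr^\alpha$ for all large $n$. Then \eqref{e:DG1} gives (b).

Letting $n\to\infty$ in \eqref{e:DG2}, we also get, for good $z$,
\[ \int_{I(z)\cap[-1/2,0]}\Theta_{\ell,r/2}(z_\tau)\dd\tau\le C(\delta_rr^\alpha)^{1+\vartheta}. \]
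Let $X_r=\min(1,r^{-(1+\vartheta)\alpha}\Theta_{\ell,r/2})$. Together with \eqref{e:times}, this shows that $\int_{-1/2}^0\int_{S^\mu}X_r(z_\tau)\dd z\dd\tau\to0$. By the first observation of Step 2, $\int_{S^\mu}X_r\dd z\to0$. This is (a) for $(1+\vartheta)\alpha$.
\end{proof}

Let $\cP$ be the set of points of $(0,T]\times\T^3\times\R^3$ that have a relative neighborhood $\mathcal U$ with $\liminf_n\inf_{\mathcal U}f_n>0$. It is relatively open. On each compact subset of $\cP$, the functions $f_n$ have a common positive lower bound for large $n$.

\begin{lemma}\label{l:open}
The set $\cP$ is not empty.
\end{lemma}
\begin{proof}
Fix $\ell\in(0,1]$ with $|\{f>\ell\}|>0$, and fix $\alpha>6J/\vartheta$. For small $r$ and large $n$, let $u=u_n^{z,r}$ be as in Lemma \ref{l:density}(b). We apply Lemma \ref{l:DG} repeatedly, with $I=[-1,0]$ and
\[ \varrho_k=\tfrac14+2^{-k-2},\qquad\ell_k=\tfrac\ell N\big(\tfrac12+2^{-k-1}\big),\qquad d_k=\tfrac\ell N2^{-k-3},\qquad U_k=|\{u<\ell_k\}\cap\cC_{\varrho_k}|. \]
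Let $E_k$ be the set of $(\tau,y)\in[-\varrho_k,0]\times B_{\varrho_k}$ such that $u(\tau,y,\cdot)<\ell_k$ on more than half of $B_{1/4}$. Then $|E_k|\le CU_k$. At the other points $(\tau,y)$, we have $f_n\ge\ell/2$ on a set of velocities of measure $cr^3$, contained in a fixed ball. By Lemma \ref{l:cone} we can take $\lambda=cr^6$. Thus
\[ U_{k+1}\le Cr^{-6J}2^{Jk}U_k^{1+\vartheta},\qquad U_0\le r^\alpha, \]
with $C$ independent of $n$ and $r$. Since $\alpha\vartheta>6J$, we can fix $r$ so small that $Cr^{\alpha\vartheta-6J}\le2^{-J/\vartheta}$. By induction, $U_k\le2^{-Jk/\vartheta}r^\alpha\to0$. Hence, for all large $n$, we have $u^{z,r}_n\ge\ell/(2N)$ on $[-\frac14,0]\times B_{1/4}\times B_{1/4}$.
\end{proof}

\subsection{Spreading the lower bound}

This last step follows the scheme of \cite{HST20}. A qualitative version is enough here, and it works in the whole range \eqref{e:kernel}.

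\begin{proof}[Proof of Theorem \ref{t:lower}]
If the theorem is false, there is a sequence $f_n$ as above with $\inf_{\T^3\times B_1}f_n(T)\to0$. We get a contradiction by showing that $\{T\}\times\T^3\times\R^3\subset\cP$.

Let $\chi\in C_c^\infty(B_1;[0,1])$ be equal to $1$ near $0$. For $z_1=(t_1,x_1,v_1)$, $\varrho\le1$ and $\tau<t_1$, define
\[ \zeta=\chi\Big(\frac{x-x_1-(t-t_1)v}{\varrho\tau}\Big)\,\chi\Big(\frac{v-v_1}\varrho\Big)\qquad\text{for }|t-t_1|\le\tau,\ t\le T,\ x\in\R^3. \]
Then $\cT\zeta=0$. On the support of $\zeta$ we have $|L_{f_n}\zeta|\le C_1$, where $C_1$ depends on $\varrho$ and on a bound for $|v_1|$, but not on $\tau$. We use barriers $\psi$ that are negative outside this support. At a first point where $\psi$ touches $f_n$ from below,
\begin{equation}\label{e:touch}
\cT\psi\ge\cT f_n\ge L_{f_n}\psi+\int(f_n'-\psi')K_{f_n}\dd v'.
\end{equation}

\emph{Spreading in $v$.} Suppose that $v_1+w$ and $v_1+\xi$ belong to $\cP_{t_1,x_1}$, where $w\perp\xi$ and $0<|w|<|\xi|$. We claim that $z_1\in\cP$. By \eqref{e:K}, both $f_n'$ and $K_{f_n}(v,v')$ have a positive lower bound when $n$ is large, $(t,x,v)$ is near $z_1$, and $v'$ is near $v_1+w$. Fix $\varrho$ and $\tau$ so small that this holds on the support of $\zeta$, and let
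\[ \psi=\delta\Big(\frac{t-t_1+\tau}\tau\,\zeta-\frac12\Big). \]
For small $\delta$, \eqref{e:touch} would give $\delta/\tau\ge-2C_1\delta+c$, which is impossible. So $f_n\ge\psi\ge\delta/4$ near $z_1$, as claimed.

Every point of $B_{\sqrt2R}(v_0)\setminus\{v_0\}$ can be written as $v_1=v_0-w-\xi$, with $w\perp\xi$ and $0<|w|<|\xi|<R$. So if a section of $\cP$ contains $B_R(v_0)$, it contains $B_{\sqrt2R}(v_0)$. Therefore $\cP=\cP'\times\R^3$, for a relatively open set $\cP'\subset(0,T]\times\T^3$.

\emph{Spreading in $x$.} Let $\varrho=1$, $|v_1|\le R$ and $8C_1\tau\le1$. Suppose that $\{t_1-\tau\}\times\overline B_{2\tau}(x_1-\tau v_1)\subset\cP'$. Then, for some $\ell>0$ and all large $n$, we have $f_n\ge\ell\zeta$ at time $t_1-\tau$. The barrier
\[ \psi=\ell\big(\zeta-2C_1(t-t_1+\tau)-\tfrac14\big) \]
cannot satisfy \eqref{e:touch}. So $f_n\ge\psi\ge\ell/4$ near $z_1$, and $(t_1,x_1)\in\cP'$.

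In other words, if $\cP'$ contains a closed ball of radius $r\ge2\tau$ at time $t\le T-\tau$, then it contains the concentric closed ball of radius $r+(R-2)\tau$ at time $t+\tau$. By Lemma \ref{l:open}, $\cP'$ contains a ball at some time $t_0<T$. Take $R=2+2/(T-t_0)$ and $\tau=(T-t_0)/k$, with $k$ large. After $k$ steps we get $\{T\}\times\T^3\subset\cP'$.
\end{proof}

\section{Limits of solutions}\label{s:limits}

\subsection{Uniform estimates}

\begin{prop}\label{p:uniform}
Let $\cF$ be admissible. Let $f$ be a Schwartz solution on $[0,T]$ with $f(0)\in\cF$, with mass at least $m>0$, and with $\|f(t)\|_p\le N$ for all $t$. Then:
\begin{enumerate}
\item[(a)] For each $\tau>0$, the derivatives of $f$ up to order three are bounded in $L^\infty_{p+1}$ on $[\tau,T]$. If $\gamma>0$ or $\cF$ is rapidly decaying, the same holds for all derivatives and all weights.
\item[(b)] $\|f(t)-M_f\|_p\le C/t$ for $t\in(0,T]$.
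\end{enumerate}
The bounds depend on $\cF$, $m$, $N$ and, in (a), on $\tau$. They do not depend on $f$ or $T$.
\end{prop}
\begin{proof}
Applying Theorem \ref{t:lower} on intervals of length $\tau$, we get $f\ge c_\tau$ on $[\tau,T]\times\T^3\times B_1$.

Suppose that $\cF$ is bounded in $L^\infty_q$, with $q\ge p$. By \eqref{e:riccati}, $\|f(t)\|_q\le C$ for $t\le1$. For $t\ge1$, the lower bound and \eqref{e:good-sign} give a radius $R$ such that $\cM_qf\le0$ for $|v|\ge R$. If $\|f(t)\|_q>\langle R\rangle^qN$, then the supremum is attained where $|v|>R$, and so $\|f(t)\|_q$ cannot increase. Hence $\|f(t)\|_q\le C$ on all of $[0,T]$.

Now apply Theorem \ref{t:IS} if $\gamma\ge0$, or Theorem \ref{t:HST} on intervals of length $\tau/2$ if $\gamma<0$. By the choice of $q_0$, we get (a) and a bound in $C^{k_1}_{q_1}$ for $t\ge1$. Theorem \ref{t:DV} gives (b) for $t\ge2$. For $t\le2$, (b) holds because $\|M_f\|_p$ is bounded in terms of $m$ and $N$.
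\end{proof}

We use two consequences of this proposition.

\emph{Continuation.} If a Schwartz solution on $[0,T)$, $T<\infty$, is bounded in $L^\infty_p$, then it extends past $T$. Indeed, by (a) with $\cF=\{f(0)\}$, all its seminorms stay bounded. So Proposition \ref{p:short-time} applies near $T$ with a fixed $T_1$.

\emph{Compactness.} Let $f_n$ satisfy the assumptions of Proposition \ref{p:uniform} uniformly, and let $f_n(0)\to f_0$ in distributions. By (a), a subsequence converges in $L^\infty_p$, together with its derivatives up to order two, uniformly on each $[\tau,T]$. By \eqref{e:weak}, $|\iint(f_n(t)-f_n(0))\Phi|\le C_\Phi t$ for every test function $\Phi$. So the limit is a classical solution with initial data $f_0$. It inherits the bounds (a), in the sense of weak derivatives, and (b).

Combining these two facts with \eqref{e:approx} and \eqref{e:T0}, we obtain the following.

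\begin{cor}\label{c:local}
Let $f_0\ge0$ be any nonzero function in $L^\infty_{q_0}(\T^3\times\R^3)$, rapidly decaying if $\gamma=0$. Then \eqref{e:boltzmann} has a classical solution with initial data $f_0$ on $[0,c/\|f_0\|_p]$.
\end{cor}

\subsection{Weak-strong uniqueness}

\begin{prop}\label{p:unique}
Let $g$ be a Schwartz solution on $[0,T]$, and let $f$ be a classical solution on $[0,T]$ with initial data $g(0)$. Then $f=g$.
\end{prop}

For $\gamma<0$ and data without vacuum, compare with the uniqueness theorem of \cite{HST25}. Step 2 below is a version of the weighted $L^1$ estimates for the homogeneous equation; see \cite{DM}.

\begin{proof}
Let $h=f-g$. Constants may depend on $g$ and on $\sup_t\|f(t)\|_p$.

\emph{Step 1: the initial data is attained strongly.} We claim that
\begin{equation}\label{e:trace}
\fint_0^t\!\iint|h|\vv^2\to0\quad\text{as }t\to0.
\end{equation}
By the decay in $v$, it suffices to consider the norm of $L^1(\Omega_t)$, where $\Omega_t=(0,t)\times\T^3\times B_{R_0}$ and $R_0$ is fixed. Fix $R\ge1$. For small $t$, define $\eps\le1$ and $\kappa$ by
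\[ \eps^{2s}=R^9t,\qquad\kappa=\eps tR^{-4}. \]

If $\Phi$ has frequency $\beta\ge1/\eps$, then \eqref{e:weak} gives $|\int_0^t\iint h\,\cT\Phi|\le C(1+t\beta^{2s})\le C(\eps\beta)^2$. So Lemma \ref{l:averaging}, applied to $h\one_{(0,t)}$, yields
\[ \|h_\eps-h_{\eps,\kappa}\|_{L^1(\Omega_t)}\le C_{R_0}R^{-1/2}t. \]

Next, let $t_1\le t$, and let $\Psi(x,v)$ be a test function with $|\Psi|\le1$. We test the equation for $h$ on $(0,t_1)$ against $\Phi(\tau,x,v)=\Psi_{\eps,\kappa}(x+(t_1-\tau)v,v)$. This function has frequency $CR^4/\eps$ and satisfies $\cT\Phi=0$. Since $h$ tends weakly to zero at the initial time, \eqref{e:weak} gives
\[ \|h_{\eps,\kappa}(t_1)\|_{L^1}\le Ct(R^4/\eps)^{2s}\le C/R. \]

Finally, by \eqref{e:coercive} and Cauchy--Schwarz, for any $\eta>0$,
\[ t^{-1}\|f-f_\eps\|_{L^1(\Omega_t)}\le2\eta+C_{\eta,R_0}R^{9/2}\Big(\int_0^t\!\!\int_{\T^3}(1+\cE(f))\Big)^{1/2}. \]
The last integral tends to zero with $t$, by \eqref{e:energy}. Also $g-g_\eps\to0$ uniformly. Hence
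\[ \limsup_{t\to0}t^{-1}\|h\|_{L^1(\Omega_t)}\le C_{R_0}R^{-1/2}+2\eta. \]
Letting $R\to\infty$ and $\eta\to0$, we get \eqref{e:trace}.

\emph{Step 2: stability.} For $t>0$, we have $\cT h=Q(f,h)+Q(h,g)$. If $H\ge0$, then $Q(H,g)\ge-C\Lambda_H\omega_p$. This follows from \eqref{e:carleman} and \eqref{e:Kupper}, using Taylor's formula for $|v'-v|\le1$ and $g'\ge0$ elsewhere. Applying this to the positive and negative parts of $h$, we get
\[ |Q(h,g)|\le Q(|h|,g)+C\Lambda_h\omega_p. \]
Let $h^\delta=\sqrt{h^2+\delta^2}-\delta$. By convexity and \eqref{e:carleman},
\[ \cT h^\delta\le Q(f,h^\delta)+c_0(f*|\cdot|^\gamma)(|h|-h^\delta)+Q(|h|,g)+C\Lambda_h\omega_p. \]
Integrate against $\vv^2$, use \eqref{e:J}, and let $\delta\to0$. Since $\gamma+2s\le2$, we have $\int\Lambda_h\omega_p\vv^2\dd v\le C\int|h|\vv^2\dd v$. Since $\cJ$ is antisymmetric,
\[ \cJ(f,|h|)+\cJ(|h|,g)=\cJ(h,|h|)\le C\|h\|_p\int|h|\vv^2\dd v. \]
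Therefore $\frac{\mathrm d}{\mathrm dt}\iint|h|\vv^2\le C\iint|h|\vv^2$ on $(0,T]$. Together with \eqref{e:trace}, this gives $h=0$.
\end{proof}

\section{Existence of global solutions}

\begin{proof}[Proof of Theorem \ref{t:main}]
We enlarge $\cF$ so that it contains $g(0)$ and the approximations \eqref{e:approx} of its original elements. It remains admissible, and rapidly decaying if it was so. Let
\[ N_0=\sup_{f_0\in\cF}\|f_0\|_p,\qquad N=1+\max\big(2N_0,\ \sup_t\|g(t)\|_p\big). \]
We may assume that $\eps<1$ and $\tau\le T_0$, with $T_0$ as in \eqref{e:T0}.

Consider first a Schwartz function $f_0\in\cF$, and its maximal Schwartz solution $f$. Let $T(f_0)\in(T_0,\infty]$ be the first time at which $\|f(t)\|_p=N$. By continuation, $f$ exists up to that time. We claim that, if $\delta$ in \eqref{e:weakly-close} is small enough, then
\begin{equation}\label{e:claim}
\|f(t)-g(t)\|_p\le\eps\quad\text{for every finite }t\in[\tau,T(f_0)].
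\end{equation}

Suppose not. Then there are solutions $f_n$ with $f_n(0)\to g(0)$ in $H^{-1}$, and times $t_n\in[\tau,T(f_n(0))]$ with $\|f_n(t_n)-g(t_n)\|_p>\eps$. By the uniform decay in $v$, the mass, momentum and energy of $f_n$ converge to those of $g$. So $\|M_{f_n}-M_g\|_p\to0$, and Proposition \ref{p:uniform} applies on $[0,t_n]$ with constants independent of $n$. After passing to a subsequence, $t_n\to t_*\in[\tau,\infty]$.

If $t_*=\infty$, then Proposition \ref{p:uniform}(b), applied to $f_n$ and to $g$, gives
\[ \|f_n(t_n)-g(t_n)\|_p\le C/t_n+\|M_{f_n}-M_g\|_p\to0. \]
If $t_*<\infty$, then by compactness a subsequence converges on $(0,t_*)$ to a classical solution with initial data $g(0)$. By Proposition \ref{p:unique}, the limit is $g$. By Proposition \ref{p:uniform}(a), the maps $t\mapsto f_n(t)\in L^\infty_p$ are uniformly Lipschitz on $[\tau/2,t_n]$. So again $\|f_n(t_n)-g(t_n)\|_p\to0$. In both cases we have a contradiction, and \eqref{e:claim} follows.

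Since $\eps<1$, \eqref{e:claim} implies that $T(f_0)=\infty$. Now \eqref{e:aim} and the bounds on derivatives follow from \eqref{e:claim} and Proposition \ref{p:uniform}.

It remains to consider $t\le\tau$ when $\|f_0-g(0)\|_p<\delta$. Apply \eqref{e:max} to $h=f-g$, with $A=\|h\|_p$ and $\cT h=Q(f,h)+Q(h,g)$. In the integrals over $\cI$, use the identity $h'K_f+g'K_h=f'K_h+h'K_g$. Then \eqref{e:bilinear} and Lemma \ref{l:barrier} give
\[ \dot A\,\omega_p\le A\cM_pf+C\|g\|_{C^2_{p+2}}A\omega_p\le CA\omega_p. \]
So $A\le e^{C\tau}\delta\le\eps$ on $[0,\tau]$, after decreasing $\delta$.

For general $f_0$, we apply the above to the approximations $f^k_0$ of \eqref{e:approx}, which satisfy the same smallness conditions for large $k$. All the estimates are uniform in $k$, and we pass to the limit by compactness.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:homogeneous}]
By Proposition \ref{p:unique}, the maximal Schwartz solution $g$ with data $g_0$ does not depend on $x$. The conservation laws and the decay of entropy then give \eqref{e:hydro}. By Theorem \ref{t:IS}, $\|g(t)\|_p$ is bounded. So $g$ is global, and Theorem \ref{t:main} applies.
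\end{proof}

\begin{proof}[Proof of Theorem \ref{t:knudsen}]
As before, it is enough to obtain uniform estimates for Schwartz data. Let $\eps\le1$ and $n=\lceil1/\eps\rceil$. Let $f$ be the maximal Schwartz solution with data $\eps f_0$, and define
\[ F(t,x,v)=nf(nt,nx,v). \]
Then $F$ solves \eqref{e:boltzmann} and has period $1/n$ in each space variable. Since $1\le n\eps\le2$, the functions $F(0)$ lie in a fixed family of the same kind as $\cF$, and they have mass at least $m$. Let $N_0$ and $T_0$ be as in \eqref{e:T0} for this family.

Let $N>2N_0$, to be chosen. Suppose that there is a first time $T$ with $\|F(T)\|_p=N$. Then $T>T_0$. By Proposition \ref{p:uniform}(a), $\|\nabla_xF\|_p\le C_N$ on $[T_0/2,T]$. By periodicity,
\[ |F(t,x,v)-F(t,y,v)|\le C_Nn^{-1}\omega_p(v)\qquad\text{for all }x,y\in\T^3,\ t\in[T_0/2,T]. \]
Hence the mass, energy and entropy densities differ from their averages in $x$ by at most $C_Nn^{-1/2}$. The first two averages are conserved, and the third does not increase. So, if $n$ is large depending on $N$, then \eqref{e:hydro} holds on $[T_0/2,T]$ with constants that depend only on $m$ and $N_0$.

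When $\gamma\le0$, the norms $\|F(T_0/2)\|_q$ are also bounded independently of $N$, by \eqref{e:T0}. Theorem \ref{t:IS} now gives $\|F(T)\|_p\le N_1$, where $N_1$ depends only on $\cF$ and $m$. Choose $N>\max(N_1,2N_0)$, and then choose $\eps_0$ so small that $n$ is as large as required. We reach a contradiction.

Thus $F$ is global and $\|F(t)\|_p<N$ for all $t$. Proposition \ref{p:uniform} gives the bounds on its derivatives, and $\|F(t)-M_F\|_p\le C/t$. The last inequality is unchanged when we undo the scaling.
\end{proof}

\end{document}
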